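\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{Blow-up for systems of semilinear wave equations with dissipative structure in two and three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We ask whether nonlinear dissipation keeps large solutions of wave systems smooth. For every sufficiently large odd integer $p$, we construct smooth compactly supported data for which the $\R^9$-valued solution to $\Box u=-|\pa_tu|^{p-1}\pa_tu$ in three space dimensions blows up in finite time. The blow-up is self-similar up to a rotation. Thus, for systems, the global solutions given by the Lions--Strauss theory need not be smooth. We also show that blow-up occurs in two space dimensions for a cubic system satisfying the strict Agemi condition.

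\section{Introduction and the main results}

This paper is concerned with large solutions to the semilinear system
\begin{equation}\label{eq}
 \Box u=F(\pa u),\qquad (t,x)\in(0,\infty)\times\R^n,
\end{equation}
with
\begin{equation}\label{data}
 u(0,x)=f(x),\quad (\pa_tu)(0,x)=g(x),\qquad f,g\in C_0^\infty(\R^n;\R^N).
\end{equation}
Here $u$ takes values in $\R^N$, $\Box=\pa_t^2-\Delta_x$, and $\pa u=(\pa_au)_{0\le a\le n}$ with $\pa_0=\pa_t$. The nonlinearity $F$ is a homogeneous polynomial of odd degree $p$ which is dissipative in the sense that
\begin{equation}\label{diss}
 \pa_tu\cdot F(\pa u)\le -c_0|\pa_tu|^{p+1}
\end{equation}
for all values of $\pa u$, with some $c_0>0$. The energy is then non-increasing. We denote by $T^*$ the lifespan of the $C^\infty$-solution, and we ask whether $T^*=\infty$.

Much is known for small data. Let $n=2$ and $p=3$, and let $F^{\rm red}(\omega,Y)$ be the value of $F$ at $\pa_au=\omega_aY$, where $\omega_0=-1$ and $\omega=(\omega_1,\omega_2)\in\Sph^1$. For $N=1$, Hoshiga~\cite{Hos} and Kubo~\cite{Ku} proved Agemi's conjecture that $YF^{\rm red}(\omega,Y)\ge0$ implies small data global existence. Katayama--Matsumura--Sunagawa~\cite{KMS} extended this to systems with $Y\cdot{\mathcal A}(\omega)F^{\rm red}(\omega,Y)\ge0$ for a continuous family of positive-definite matrices ${\mathcal A}(\omega)$. They also proved that the energy of small solutions tends to zero if the inequality is strict for $Y\ne0$ (see \cite{KMuS} for single equations). We call this the strict Agemi condition. It follows from \eqref{diss}, with ${\mathcal A}=I$.

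For large data, the basic example is the power damping
\begin{equation}\label{power}
 \Box u=-|\pa_tu|^{p-1}\pa_tu.
\end{equation}
For any $n$, $N$ and $p$, the monotonicity method of Lions--Strauss~\cite{LS} gives a unique global solution with $(u,\pa_tu)\in L^\infty_{\rm loc}([0,\infty);H^2\times H^1)$. However, the scale-invariant space for $n=3$ is $\dot H^{k_c}\times\dot H^{k_c-1}$ with
$$
 k_c=\frac52-\frac1{p-1},
$$
so this bound is supercritical when $p>3$. Whether the solution stays smooth is a long-standing question, and the known results point towards regularity. Joly--M\'etivier--Rauch~\cite{JMR} showed that the damping can smooth out focusing singularities. For real-valued radial data in $\R^3$, global regularity was proved by Todorova--U\u{g}urlu--Yordanov~\cite{TUY} for $p=3$, and by Wakasa--Yordanov~\cite{WY} for every odd $p\ge3$. The problem without radial symmetry is posed as open in \cite{WY}.

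Our main result answers the question negatively for systems. We identify $\R^9$ with the space of real $3\times3$ matrices, and we define the matrix $J$ by $JX=e_3\times X$, where $e_3=(0,0,1)^T$.

\begin{thm}\label{Thm3D}
Let $n=3$ and $N=9$. For every sufficiently large odd integer $p$, there exist $f,g\in C_0^\infty(\R^3;\R^9)$ such that the solution to \eqref{power} with \eqref{data} has $T^*=1$ and satisfies
\begin{equation}\label{spiral}
 \pa_tu(t,x)=(1-t)^{-\frac1{p-1}}\,e^{\gamma\log(1-t)J}\,\Phi\Bigl(\frac{x}{1-t}\Bigr),
 \qquad 0\le t<1,\ |x|\le1-t.
\end{equation}
Here $\gamma>0$, and $\Phi$ is smooth in a neighborhood of the closed unit ball and does not vanish on the unit sphere. In particular, $\|\pa_tu(t)\|_{L^\infty}\to\infty$ as $t\to1-0$.
\end{thm}

\begin{cor}\label{Cor}
Let $p$ be as in Theorem~\ref{Thm3D}. For any $n\ge3$ and $N\ge9$, there are data \eqref{data} for which $T^*<\infty$ for \eqref{power}. If $n=3$, they can be taken arbitrarily small in $H^k\times H^{k-1}$ for any given $k\in[1,k_c)$, while $\|\pa_tu(t)\|_{H^{k'-1}}\to\infty$ as $t\to T^*-0$ for every $k'>k_c$.
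\end{cor}

Theorem~\ref{Thm3D} and Corollary~\ref{Cor} will be proved in Section~\ref{Sec3D}.

\begin{rem}
The dimension three cannot be lowered. If $n=2$, the Lions--Strauss bound shows that $\Box\pa_tu\in L^\infty_{\rm loc}H^{-\eps}$ for every $\eps>0$. The Strichartz estimates then give $\pa_tu\in L^q_{\rm loc}L^\infty$ for every $q<\infty$, which implies $T^*=\infty$.
\end{rem}

\begin{rem}
Our proof uses the vector structure in an essential way. The cases $N<9$, including that of real-valued non-radial solutions, are not decided here. We do not obtain an explicit bound for $p$, and we make no claim about stability.
\end{rem}

Let us describe the mechanism. The ansatz \eqref{spiral} leads to a system of ODEs for an $\R^3$-valued profile $V$, which has to be regular both at the origin and on the light cone. For large $p$, the damping acts as the constraint $|V|\le1$. On the cone we have $|V|=1$, and the angular dependence produces a large derivative $V'$ pointing out of the unit ball. Regularity at the origin requires a derivative pointing into the ball. The damping removes only the normal part of $V'$. The tangential part survives and is slowly turned around by the rotation, until $V$ leaves the constraint in the required direction. This takes place in a thin layer along the cone, where the limit $p\to\infty$ can be solved explicitly.

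We now return to the two-dimensional cubic systems of \cite{KMS}, which need not be monotone. Our second result shows that the smallness assumption there cannot be removed.

\begin{thm}\label{Thm2D}
Let $n=2$ and $p=3$. There exist $N$, a cubic nonlinearity $F$ satisfying \eqref{diss}, and data \eqref{data} such that $T^*<\infty$ for \eqref{eq}.
\end{thm}

Theorem~\ref{Thm2D} will be proved in Section~\ref{Sec2D}.

\begin{rem}
The closest earlier blow-up results concern conservative defocusing equations. Tao~\cite{Tao} obtained blow-up for a wave system in $\R^3$ with a specially constructed potential. In Section~\ref{Sec2D} we borrow his idea of choosing the solution first and the nonlinearity afterwards. For the defocusing power nonlinearity in higher dimensions, see Shao--Wei--Zhang~\cite{SWZ,SWZ2} and Cadiot--Ionescu--Palasek~\cite{CIP}. A large odd power is also used in \cite{OAI} to obtain self-similar blow-up for a Schr\"odinger equation. Equivariant self-similar solutions go back to Shatah's work~\cite{Sha} on wave maps.
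\end{rem}

\section{Preliminaries}\label{Prelim}

\subsection{The profile equation}

In Sections~\ref{Prelim} and \ref{Sec3D}, $n=3$ and $p$ is an odd integer. We write $G(X)=|X|^{p-1}X$ for both vectors and matrices, and $X\otimes Y=XY^T$ for $X,Y\in\R^3$. For $\gamma>0$ we put
$$
 \beta=\frac1{p-1},\qquad K=\gamma J-\beta I.
$$
Then $|\lambda^KX|=\lambda^{-\beta}|X|$ and $G(\lambda^KX)=\lambda^{K-1}G(X)$ for $\lambda>0$. If $u$ solves \eqref{power}, then $v=\pa_tu$ solves
\begin{equation}\label{eqv}
 \Box v+\pa_tG(v)=0.
\end{equation}
Let $\tau=1-t$, $r=|x|$ and $\omega=x/r$. With a constant $a>0$, we look for $v$ of the form
\begin{equation}\label{ansatz}
 v=(4a)^\beta(\tau+r)^KV(z)\otimes\omega=(4a)^\beta\tau^{K-1}U(\zeta)\otimes x,
\end{equation}
where $V$ and $U$ are $\R^3$-valued and
\begin{equation}\label{VU}
 \zeta=\frac r\tau,\qquad z=\frac{\tau-r}{\tau+r}=\frac{1-\zeta}{1+\zeta},\qquad V(z)=(1+\zeta)^{-K}\zeta U(\zeta).
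\end{equation}
The light cone corresponds to $z=0$, and the origin to $z=1$.

Let $\pa_\pm$ be the derivatives with respect to the coordinates $\tau\pm r$. Then $\pa_t=-\pa_+-\pa_-$ and
$\Box(r^{-1}\phi\otimes\omega)=r^{-1}(4\pa_+\pa_-\phi+2r^{-2}\phi)\otimes\omega$ for $\phi=\phi(t,r)$. In terms of $Y=(1-z)V$ and
$$
 H=a(1-z)G(V),
$$
equation \eqref{eqv} therefore reads $zY''-KY'-2(1-z)^{-2}Y+(1-z)H'+KH=0$. Dividing by $1-z$, we obtain the {\em profile equation}
\begin{equation}\label{prof}
 zV''=\Bigl(K+\frac{2z}{1-z}\Bigr)V'+\frac{2V}{(1-z)^2}-\frac{KV}{1-z}-H'-\frac{KH}{1-z}.
\end{equation}
Since $\Box(\phi\otimes x)=(\pa_t^2\phi-\pa_r^2\phi-4r^{-1}\pa_r\phi)\otimes x$, an equivalent form is
\begin{equation}\label{profU}
 (1-\zeta^2)\Bigl(U''+\frac4\zeta U'\Bigr)+2K\zeta U'-(K-1)(K-2)U={\mathcal N}(U),
\end{equation}
where ${\mathcal N}(U)=4a(\zeta\pa_\zeta+2-K)\bigl(|\zeta U|^{p-1}U\bigr)$.

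At the singular point $z=0$ we will use the classical theorem of Briot and Bouquet. A proof of the following version is given in the appendix.

\begin{lem}\label{LemBB}
Let ${\mathcal F}(z,X)$ be holomorphic near $(0,X_0)$, and real for real arguments, with $X_0$ real. Suppose that ${\mathcal F}(0,X_0)=0$ and that no eigenvalue of $\pa_X{\mathcal F}(0,X_0)$ is a positive integer. Then $zX'={\mathcal F}(z,X)$, $X(0)=X_0$, has a real-analytic solution near $z=0$. If ${\mathcal F}$ and $X_0$ depend continuously on a parameter in a compact set, then so does the solution, on an interval independent of the parameter.
\end{lem}

\subsection{The limit problem}

Our shooting parameter is $\Theta=(\chi,h,S)\in(0,\pi/2)\times(0,\infty)\times(2,\infty)$. We put $c=\cos\chi$ and $d=\sin\chi$, and we use the orthonormal basis
$$
 \nu=(d,0,c)^T,\qquad k_1=(-c,0,d)^T,\qquad k_2=(0,1,0)^T.
$$
It satisfies
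\begin{equation}\label{frame}
 J\nu=dk_2,\qquad Jk_1=-ck_2,\qquad Jk_2=-d\nu+ck_1,\qquad e_3=c\nu+dk_1.
\end{equation}
We also set $\Pi=I-\nu\otimes\nu$ and
$$
 R=\sqrt{h^2+\frac4{d^2}},\qquad \rho=\frac{cR}d,\qquad
 s_e=\frac1c\Bigl(\pi+\arcsin\frac2{dR}\Bigr),\qquad D=s_e+S.
$$
Note that $D>4$. Define $w_*\colon[0,D]\to\R^3$ as the continuous function with
\begin{align*}
 w_*(s)&=R\cos(cs)\,k_1-R\sin(cs)\,k_2, &&0\le s\le s_e,\\
 \dot w_*(s)&=Jw_*(s)+2\nu, &&s_e\le s\le D,
\end{align*}
where the dot denotes $d/ds$. It will be the limit of $\gamma V'$ for the solution which is regular on the cone. The corresponding limit for the solution which is regular at the origin is described by
$$
 Z(\sigma)=-2\int_0^\sigma e^{-\sigma'J}\nu\,d\sigma'.
$$

\begin{lem}\label{LemLimit}
There is a closed ball $\cB$ in the parameter space, with center $\Theta_*$, having the following properties.

\noindent{\rm(i)} For $\Theta\in\cB$, the functions $y_*=\nu\cdot w_*$ and $q_*=\Pi w_*$ satisfy $y_*(D-1)<0$ and
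\begin{equation}\label{limit}
 \dot q_*=\Pi J(q_*+y_*\nu),\qquad
 y_*(s)=\min_{0\le\sigma\le s}\int_\sigma^s\bigl(2+\nu\cdot Jq_*(s')\bigr)ds'
\end{equation}
for $0\le s\le D-1/2$.

\noindent{\rm(ii)} The map $\Psi(\Theta)=w_*(D-1)-Z(1)$ vanishes in $\cB$ only at $\Theta_*$, and its Jacobian there is not zero.
\end{lem}

\begin{rem}
The second relation in \eqref{limit} is Skorokhod's reflection formula~\cite{Sko} for the constraint $y_*\le0$.
\end{rem}

\begin{proof}
We begin with (ii). Since $e^{-\sigma J}\nu=(d\cos\sigma,-d\sin\sigma,c)^T$, we have
\begin{equation}\label{Z}
 Z(\sigma)=-2(c^2\sigma+d^2\sin\sigma)\nu-2cd(\sigma-\sin\sigma)k_1+2d(1-\cos\sigma)k_2.
\end{equation}
The function $s\mapsto Z(D-s)$ also solves $\dot w=Jw+2\nu$, and $w_*(s_e)=-hk_1+(2/d)k_2$. Hence
$$
 \Psi=e^{(S-1)J}\bigl(w_*(s_e)-Z(S)\bigr)=e^{(S-1)J}\bigl(2d^2\psi_1\nu-\psi_2k_1+2d\psi_3k_2\bigr),
$$
where
$$
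 \psi_1=S\cot^2\chi+\sin S,\qquad \psi_2=h-2cd(S-\sin S),\qquad \psi_3=\cot^2\chi+\cos S.
$$
Let $S_*$ be the root of $\tan S=S$ in $(\pi,3\pi/2)$. Define $\chi_*$ by $\cot^2\chi_*=-\cos S_*$, and then $h_*>0$ by $\psi_2=0$. All the $\psi_j$ vanish at $\Theta_*=(\chi_*,h_*,S_*)$. Since $\pa_S\psi_1=\psi_3$, the Jacobian of $(\psi_1,\psi_2,\psi_3)$ with respect to $(\cot^2\chi,h,S)$ at $\Theta_*$ equals $-S_*\sin S_*\ne0$. Thus (ii) holds for every small ball $\cB$.

Next we show that
\begin{equation}\label{neg}
 y_*(s)<0,\qquad s_e<s\le D-1/2,\quad\Theta\in\cB,
\end{equation}
if $\cB$ is small. For $\Theta=\Theta_*$ we have $w_*(s)=Z(\sigma)$ with $\sigma=D-s\in(0,S_*)$, so that
$$
 y_*(s)=-2d^2\sigma\Bigl(\frac{\sin\sigma}\sigma-\frac{\sin S_*}{S_*}\Bigr).
$$
This is negative, because $\sigma^{-1}\sin\sigma$ is strictly decreasing on $(0,S_*]$. For every $\Theta$, \eqref{frame} gives $y_*=\dot y_*=0$ and $\ddot y_*=-cdh<0$ at $s=s_e+0$. So \eqref{neg} follows by continuity.

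The first equation in \eqref{limit} is immediate from \eqref{frame}. The integrand in the second one equals $2+dR\sin(cs)\ge0$ on $[0,s_e]$, and equals $\dot y_*$ on $[s_e,D]$. For $s\le s_e$ the minimum is therefore $0=y_*(s)$. For $s>s_e$, \eqref{neg} shows that it is attained at $\sigma=s_e$, where its value is $y_*(s)$.
\end{proof}

From now on we let $\Theta\in\cB$ and choose
\begin{equation}\label{param}
 \gamma=\frac D{\log p},\qquad a=\frac{2\beta\gamma}\rho,\qquad z_0=\frac\gamma p,\qquad z_1=e^{-1/\gamma}=p^{-1/D}.
\end{equation}
We always assume that $p$ is large. The constants $C$, and the symbols $O$ and $o$ as $p\to\infty$, are uniform in $\Theta\in\cB$. Observe that
\begin{equation}\label{small}
 z_1\ge p^{-1/4},\qquad z_1+\beta=O(\gamma^m)\quad\text{for every }m.
\end{equation}

\subsection{Solutions which are regular at the origin}

The damping is negligible where $|V|$ stays slightly below $1$. This allows us to solve the Dirichlet problem on $[z_1,1]$. We put $\zeta_1=(1-z_1)/(1+z_1)$.

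\begin{lem}\label{LemIn}
For $X\in\R^3$ with $|X|\le1-z_1$, there is a solution $V_{\rm in}$ to \eqref{prof} on $[z_1,1)$ such that $V_{\rm in}(z_1)=X$ and the corresponding function $U(|x|)$ is smooth for $|x|\le\zeta_1$. The vector $V_{\rm in}'(z_1)$ depends continuously on $(\Theta,X)$, and uniformly in $X$ we have
\begin{equation}\label{DtN}
 \gamma V_{\rm in}'(z_1)=-2\int_0^1e^{-\sigma J}X\,d\sigma+o(1).
\end{equation}
\end{lem}

\begin{proof}
We first treat the linear equation. The left-hand side of \eqref{profU} comes from the radial wave operator in $\R^5$. Averaging the plane waves $(\tau+x\cdot\eta)^{K-1}$ over $\eta\in\Sph^4$, we see that it annihilates the matrix
$$
 \cU(\zeta)=\int_{-1}^1(1-\sigma^2)(1+\zeta\sigma)^{K-1}d\sigma.
$$
Let $\cV(z)=(1+\zeta)^{-K}\zeta\,\cU(\zeta)$. With $\mu=z+(1-z)\theta$, we have
\begin{align}
 \cV(z)&=4(1-z)\int_0^1\theta(1-\theta)\mu^{K-1}d\theta,\label{V1}\\
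 -\cV'(z)&=4\int_0^1\theta(1-\theta)\mu^{K-1}d\theta+4(1-z)(1-K)\int_0^1\theta(1-\theta)^2\mu^{K-2}d\theta\label{V2}\\
 &=4\int_0^1(1-\theta)(1-2\theta)\mu^{K-1}d\theta,\label{V3}
\end{align}
where the last line follows by integration by parts. Since $\theta\le\mu$ and $z_1^{-\beta}\to1$, \eqref{V1} and \eqref{V3} yield
\begin{equation}\label{Vasym}
\begin{split}
 \cV(z_1)&=2I+o(1),\\
 \gamma\cV'(z_1)&=-4\gamma\int_{z_1}^1\mu^{K-1}d\mu+O(\gamma)=-4\int_0^1e^{-\sigma J}d\sigma+o(1).
\end{split}
\end{equation}

The matrix $K$ is normal, with eigenvalues $-\beta$ and $-\beta\pm i\gamma$. Replace $K$ by one of them, and let $z_1\le z<1$. Because $-1\le\gamma\log\mu\le0$, the numbers \eqref{V1} and \eqref{V2} lie in a common sector of opening $1+\gamma<\pi/2$. Hence the modulus of each eigenvalue of $\cV(z)$ is non-increasing on $[z_1,1]$. It follows that $|\cV(z)\cV(z_1)^{-1}X|\le|X|$. Thus $U_X=\cU(\zeta)\cV(z_1)^{-1}X$ satisfies
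\begin{equation}\label{UX}
 |\zeta U_X(\zeta)|\le1-z_1\quad\text{on }[0,\zeta_1],\qquad \|U_X\|_{C^1[0,\zeta_1]}\le p^C.
\end{equation}

Now replace the right-hand side of \eqref{profU} by $\phi\in C^0[0,\zeta_1]$. A $C^2$-solution with $U(0)=U'(0)=0$ is obtained from the Volterra equation
$$
 U'(\zeta)=\int_0^\zeta\Bigl(\frac\sigma\zeta\Bigr)^4\,
 \frac{\phi(\sigma)-2K\sigma U'(\sigma)+(K-1)(K-2)U(\sigma)}{1-\sigma^2}\,d\sigma.
$$
As $1-\zeta_1\ge z_1\ge p^{-1/4}$, the Gronwall lemma gives $\|U\|_{C^1}\le p^C\|\phi\|_{C^0}$. Subtracting $\cU(\zeta)\cU(\zeta_1)^{-1}U(\zeta_1)$, we get a solution ${\mathcal S}\phi$ which vanishes at $\zeta_1$. By \eqref{Vasym}, the operator ${\mathcal S}\colon C^0\to C^1$ has norm at most $p^C$.

On the ball $\|U-U_X\|_{C^1}\le1/p$ we have $|\zeta U|\le1-z_1/2$ by \eqref{UX}. There, both the size and the Lipschitz constant of ${\mathcal N}\colon C^1\to C^0$ are bounded by
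$$
 p^C(1-z_1/2)^{p-3}\le p^Ce^{-\sqrt p}.
$$
Therefore $U\mapsto U_X+{\mathcal S}{\mathcal N}(U)$ is a contraction of this ball. Rescaling $[0,\zeta_1]$ to a fixed interval, we see that its fixed point $U$ depends continuously on $(\Theta,X)$. Let $V_{\rm in}$ correspond to $U$ through \eqref{VU}. Then $V_{\rm in}(z_1)=X$ and $V_{\rm in}'(z_1)=\cV'(z_1)\cV(z_1)^{-1}X+O(1/p)$, so \eqref{DtN} follows from \eqref{Vasym}.

Finally, $U\in C^2$ and $U'(0)=0$. Hence $\widetilde U(x)=U(|x|)$, $x\in\R^5$, is of class $C^2$. By \eqref{profU}, $\sum_{i,j}(\delta_{ij}-x_ix_j)\pa_i\pa_j\widetilde U$ is a polynomial in $(x,\widetilde U,\nabla\widetilde U)$, because $p$ is odd. Elliptic regularity shows that $\widetilde U$ is smooth, and so is its restriction to $\R^3$.
\end{proof}

\section{Proof of the blow-up in three space dimensions}\label{Sec3D}

Theorem~\ref{Thm3D} rests on the following existence result.

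\begin{prop}\label{PropProfile}
For every sufficiently large odd $p$, there exist $\Theta\in\cB$ and $\eps>0$ such that \eqref{prof}, with the parameters \eqref{param}, has a smooth solution $V$ on $(-\eps,1)$ for which $V(0)=\nu$ and $U(|x|)$ is smooth near $x=0$.
\end{prop}

Let us first deduce Theorem~\ref{Thm3D}. The function $v$ given by \eqref{ansatz} is a smooth solution to \eqref{eqv} in a neighborhood of the cone ${\mathcal C}=\{0\le t<1,\ |x|\le1-t\}$. It equals the right-hand side of \eqref{spiral} with $\Phi(x)=(4a)^\beta U(|x|)\otimes x$. Take a radial $\psi\in C_0^\infty(\R^3)$ which is supported in the domain of $\Phi$ and equals $1$ near the closed unit ball. Put
$$
 g=\psi v(0),\qquad f=\psi\,\Delta^{-1}\bigl[\psi\,(\pa_tv+G(v))|_{t=0}\bigr],
$$
where $\Delta^{-1}$ is given by the Newtonian potential. For $\widetilde u=f+\int_0^tv\,dt'$, the quantity $\Box\widetilde u+G(\pa_t\widetilde u)$ is independent of $t$ in ${\mathcal C}$ and vanishes at $t=0$. By uniqueness in cones (see \cite{So}), the smooth solution $u$ with data $(f,g)$ coincides with $\widetilde u$ in ${\mathcal C}\cap\{t<T^*\}$. In particular $T^*\le1$.

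Suppose that $T^*<1$. The data, and hence the solution, satisfy $u(t,Ox)=u(t,x)O^T$ for all orthogonal matrices $O$. Thus $|\pa_tu|$ is radial. Since the Jacobian matrix $G'$ is non-negative, the energy identities for \eqref{power} and \eqref{eqv} show that $\|\pa_tu(t)\|_{H^1}$ is bounded. For radial $\phi$ we have $r^2\phi(r)^2\le2\int_r^\infty|\phi\,\phi'|\sigma^2d\sigma$, so $r|\pa_tu|$ is bounded. Outside ${\mathcal C}$ we have $r\ge1-T^*$, and inside ${\mathcal C}$ we have $\pa_tu=v$. Hence $\pa_tu$ is bounded on $[0,T^*)\times\R^3$. The inequality $\|G(\phi)\|_{H^k}\le C_{k,p}\|\phi\|_{L^\infty}^{p-1}\|\phi\|_{H^k}$ and the energy estimate now allow us to continue $u$ beyond $T^*$, which is absurd. Therefore $T^*=1$, and Theorem~\ref{Thm3D} follows.

To obtain Corollary~\ref{Cor}, we add zero components if $N>9$. If $n>3$, we multiply the data by a cut-off function of the extra variables which equals $1$ on the unit ball, and use uniqueness in cones. For $n=3$, the data of the solution $\lambda^{1-\beta}u(t/\lambda,x/\lambda)$ have norm $O(\lambda^{k_c-k})$ in $H^k\times H^{k-1}$ as $\lambda\to0$. If $k'>k_c$, then $H^{k'-1}\subset L^m$ for some $m>3/\beta$, and \eqref{spiral} shows that $\|\pa_tu(t)\|_{L^m}$ is at least a positive multiple of $(1-t)^{(3/m)-\beta}$. This proves the corollary.

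\begin{proof}[Proof of Proposition~\ref{PropProfile}]
We shoot from the light cone to $z=z_1$, where we match with the solution of Lemma~\ref{LemIn}.
\medskip

\noindent{\bf Step 1: The solution for $z\le z_0$.}

We write \eqref{prof} as $zV''=-P(z,V)V'+Q(z,V)$, where
\begin{align*}
 P(z,V)&=-K-\frac{2z}{1-z}+a(1-z)G'(V),\\
 Q(z,V)&=\frac{2V}{(1-z)^2}-\frac{KV}{1-z}+a(1-K)G(V),
\end{align*}
and $G'(V)=|V|^{p-1}I+(p-1)|V|^{p-3}V\otimes V$. Let $P_0$ and $Q_0$ be their values at $(0,\nu)$. By \eqref{param},
$$
 \frac{P_0}\gamma=\frac{a+\beta}\gamma I-J+\frac2\rho\,\nu\otimes\nu,\qquad Q_0=2\nu+O(\gamma).
$$
The symmetric part of $P_0$ is positive-definite. We apply Lemma~\ref{LemBB} to the first-order system for $(V,V')$ at the point $(\nu,P_0^{-1}Q_0)$. Its linearization is block triangular with diagonal blocks $0$ and $-P_0$. We obtain a solution $V$, analytic near $z=0$ and continuous in $\Theta$, with $V(0)=\nu$ and $V'(0)=P_0^{-1}Q_0$. We set
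$$
 w=\gamma V'.
$$

The matrix $-J+(2/\rho)\nu\otimes\nu$ is invertible. Indeed, a vector $X$ in its kernel satisfies $\nu\cdot X=0$, hence $JX=0$, hence $X=0$ because $\nu\cdot e_3\ne0$. This matrix maps $(\rho/c)e_3=\rho\nu+Rk_1$ to $2\nu$. Thus $w_0=w|_{z=0}$ equals $\rho\nu+Rk_1+O(\gamma)$.

As long as $0\le z\le z_0$ and $|w-w_0|\le1$, we have $|V-\nu|\le Cz/\gamma=Cp^{-1}z/z_0$. Hence $|V|^{p-1}=1+O(z/z_0)$, which gives $P-P_0=O(\gamma z/z_0)$ and $Q-Q_0=O(z/z_0)$. Consequently
$$
 z(w-w_0)'=-P_0(w-w_0)+O(\gamma z/z_0).
$$
Taking the inner product with $w-w_0$ and integrating, we get $|w-w_0|\le C\gamma z/z_0$. So the solution exists up to $z_0$, and
\begin{equation}\label{init}
 w=\rho\nu+Rk_1+O(\gamma),\qquad C^{-1}\le|V|^p\le C\qquad\text{for }0\le z\le z_0.
\end{equation}

\noindent{\bf Step 2: Uniform bounds for $z_0\le z\le z_1$.}

We introduce the slow variable
$$
 s=\gamma\log(z/z_0)\in[0,s_1],\qquad s_1=D-1+\gamma\log(1/\gamma).
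$$
A dot denotes $d/ds=(z/\gamma)\,d/dz$, while a prime still denotes $d/dz$. We put $\widehat V=V/|V|$ and
$$
 M=a(1-z)|V|^p,\qquad \lambda=\frac{\gamma M}z,\qquad
 y=\widehat V\cdot w-\frac{\gamma|V|}{p(1-z)},\qquad q=w-(\widehat V\cdot w)\widehat V,
$$
and we regard $w$, $\lambda$, $y$, $q$ as functions of $s$. Then $H=M\widehat V$, and we have the exact identities
\begin{equation}\label{exact}
 M'=\frac{pM}{\gamma|V|}\,y,\qquad \dot\lambda=M'-\frac\lambda\gamma,\qquad
 \gamma\frac d{ds}\log\lambda=\frac{e^{s/\gamma}}{|V|}\,y-1.
\end{equation}
By \eqref{init} and \eqref{param},
\begin{equation}\label{init2}
 y(0)=\rho+O(\gamma)>0,\qquad q(0)=q_*(0)+O(\gamma),\qquad C^{-1}\gamma\le\lambda(0)\le C\gamma.
\end{equation}

Consider the maximal subinterval of $[0,s_1]$, starting at $0$, on which the solution exists and $|w|+\lambda\le1/\gamma$. On this interval,
$$
 |V-\nu|+M\le Cz_1\gamma^{-2},\qquad |\widehat V'|\le C\gamma^{-2},\qquad
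 \Bigl|\frac{d\widehat V}{ds}\Bigr|\le Cz_1\gamma^{-3}.
$$
Since $\dot w=zV''$, it follows from \eqref{prof} and \eqref{small} that
$$
 \dot w=Jw+2\nu-M'\widehat V+O(\gamma),\qquad w=q+y\nu+O(\gamma).
$$
The term $M'\widehat V$ may be very large, but it is exactly parallel to $\widehat V$ and does not enter the equation for $q$. We obtain
\begin{equation}\label{slow}
 \dot q=\Pi J(q+y\nu)+O(\gamma),\qquad \dot y=\varphi-M',
\end{equation}
where $\varphi$ is a continuous function satisfying
\begin{equation}\label{phi}
 \varphi=2+\nu\cdot Jq+O(\gamma).
\end{equation}
By \eqref{exact} we have $yM'\ge0$. Hence $\frac d{ds}(|q|^2+y^2)\le C(1+|q|^2+y^2)$, and so $|q|+|y|+|\varphi|\le C$. Moreover, \eqref{exact} and \eqref{slow} give
\begin{equation}\label{sum}
 \frac d{ds}(y+\lambda)=\varphi-\frac\lambda\gamma.
\end{equation}
Integrating this and recalling that $\lambda>0$, we arrive at
\begin{equation}\label{bounds}
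 |w(s)|+\lambda(s)+\frac1\gamma\int_0^s\lambda\,ds'\le C.
\end{equation}
This improves the bound $|w|+\lambda\le1/\gamma$. Therefore the solution exists up to $z_1$, and all the estimates above hold on $[0,s_1]$.
\medskip

\noindent{\bf Step 3: The reflection formula.}

Fix $\eta\in(0,1)$. We claim that, for large $p$, every interval $[b,b+\eta]\subset[0,s_1]$ contains a point at which $y+\lambda\le\eta$.

Suppose that $y+\lambda>\eta$ on such an interval, and put $b_1=b+\eta/3$ and $b_2=b+2\eta/3$. Integrating the last identity in \eqref{exact} over $[0,b_1]$, and using $|y|\le C$, \eqref{init2} and $b_1\ge\eta/3$, we get
$$
 \log\lambda(b_1)\ge-Ce^{b_1/\gamma}
$$
for large $p$. At any point of $[b_1,b+\eta]$ where $\lambda\le\eta/2$, we have $y\ge\eta/2$, and hence
\begin{equation}\label{growth}
 \gamma\frac d{ds}\log\lambda\ge\frac\eta4e^{s/\gamma}.
\end{equation}
If $\lambda\le\eta/2$ held on all of $[b_1,b_2]$, we would have
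$$
 \log\lambda(b_2)\ge e^{b_1/\gamma}\Bigl(\frac\eta4\bigl(e^{\eta/(3\gamma)}-1\bigr)-C\Bigr)>0,
$$
which is impossible. So $\lambda>\eta/2$ somewhere in $[b_1,b_2]$, and \eqref{growth} prevents $\lambda$ from falling below $\eta/2$ before $b+\eta$. Then $\int_{b_2}^{b+\eta}\lambda\,ds\ge\eta^2/6$. This contradicts \eqref{bounds} for large $p$, and the claim is proved.

We now show that, for large $p$,
\begin{equation}\label{reflect}
 0\le y(s)-\min_{0\le\sigma\le s}\int_\sigma^s\varphi\,ds'\le C\eta,\qquad \eta\le s\le s_1,
\end{equation}
with $C$ independent of $\eta$. The lower bound is clear if $y(s)\ge0$, since the minimum is non-positive. If $y(s)<0$, let $\sigma$ be the last zero of $y$ before $s$; it exists by \eqref{init2}. On $(\sigma,s]$ we have $M'<0$, so $y(s)\ge\int_\sigma^s\varphi\,ds'$ by \eqref{slow}. For the upper bound, let $0\le\sigma\le s$. By the claim there is $\sigma_1\in[0,s]$ with $|\sigma_1-\sigma|\le\eta$ and $(y+\lambda)(\sigma_1)\le\eta$. Then \eqref{sum} yields
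$$
 y(s)\le(y+\lambda)(s)\le\eta+\int_{\sigma_1}^s\varphi\,ds'\le\int_\sigma^s\varphi\,ds'+C\eta.
$$
This proves \eqref{reflect}.
\medskip

\noindent{\bf Step 4: Passage to the limit.}

Note that $s_1\le D-1/2$ for large $p$. Comparing \eqref{phi} and \eqref{reflect} with \eqref{limit}, we get
$$
 |y(s)-y_*(s)|\le\int_0^s|q-q_*|\,ds'+C(\eta+\gamma),\qquad \eta\le s\le s_1,
$$
while $|y-y_*|\le C$ on $[0,\eta]$. We insert this in the difference of the equations for $q$ and $q_*$. By \eqref{init2} and the Gronwall lemma, $|q-q_*|\le C(\eta+\gamma)$ on $[0,s_1]$. Since $\eta$ is arbitrary, $w-w_*=o(1)$ uniformly on $[1,s_1]$.

The interval $\gamma z_1\le z\le z_1$ corresponds to $D-1\le s\le s_1$, and $s_1=D-1+o(1)$. Thus
\begin{equation}\label{outer}
 V(z)=\nu+o(1),\qquad \gamma V'(z)=w_*(D-1)+o(1),\qquad \gamma z_1\le z\le z_1.
\end{equation}
By Lemma~\ref{LemLimit}\,(i) and the compactness of $\cB$, we have $|V|'\le-1/(C\gamma)$ on this interval. On $[0,\gamma z_1]$ we have $|V|'\le C/\gamma$. Hence, for large $p$,
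\begin{equation}\label{below}
 |V(z_1)|\le1+Cz_1-\frac{(1-\gamma)z_1}{C\gamma}\le1-z_1.
\end{equation}

\noindent{\bf The final step.}

Thanks to \eqref{below}, we can apply Lemma~\ref{LemIn} with $X=V(z_1)$. The map
$$
 \Psi_p(\Theta)=\gamma\bigl(V'(z_1)-V_{\rm in}'(z_1)\bigr)
$$
is continuous from $\cB$ to $\R^3$. By \eqref{outer} and \eqref{DtN}, it converges to $\Psi$ uniformly on $\cB$ as $p\to\infty$. By Lemma~\ref{LemLimit}\,(ii), the Brouwer degree of $\Psi$ on $\cB$ with respect to $0$ is $\pm1$. Hence $\Psi_p$ has a zero in $\cB$ for every large odd $p$. For this value of $\Theta$, the solutions $V$ and $V_{\rm in}$ have the same Cauchy data at the regular point $z_1$ of \eqref{prof}. Together they form the desired solution.
\end{proof}

\section{Proof of the blow-up in two space dimensions}\label{Sec2D}

This section is independent of Sections~\ref{Prelim} and \ref{Sec3D}, and we reuse some letters. For $(t,x)\in\R^{1+2}\setminus\{0\}$ we put $\rho=(t^2+|x|^2)^{1/2}$ and $\theta=(\theta_0,\theta_1,\theta_2)=(t,x)/\rho\in\Sph^2$. For a vector-valued function $P$ on $\Sph^2$, we define $V[P]$ and $W[P]$ by
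$$
 \pa_t\bigl(\rho^{1/2}P(\theta)\bigr)=\rho^{-1/2}V[P](\theta),\qquad
 -\Box\bigl(\rho^{1/2}P(\theta)\bigr)=\rho^{-3/2}W[P](\theta).
$$
Let $\cP_l$ be the space of restrictions to $\Sph^2$ of real polynomials of degree at most $l$. We have
\begin{equation}\label{mono}
 \pa_a(\rho^k\theta^\alpha)=\rho^{k-1}\Bigl((k-|\alpha|)\theta_a\theta^\alpha+\frac{\pa\theta^\alpha}{\pa\theta_a}\Bigr).
\end{equation}
Hence $V$ maps $\cP_l$ to $\cP_{l+1}$, and $W$ maps $\cP_l$ to $\cP_{l+2}$. We first find a singular function which loses energy at every point.

\begin{lem}\label{LemP}
There are vectors of polynomials $P^0$ and $\Lambda$ such that $V[P^0]\cdot W[P^0]>0$ and $\Lambda\cdot V[P^0]=1$ on $\Sph^2$.
\end{lem}

\begin{proof}
Write $c=\theta_0$ and $h(c)=\max\{3/4-c,0\}^{20}$. For $\kappa>0$, consider the $\mathbb C^3=\R^6$-valued function
$$
 \phi=\kappa^{-1}\rho^{1/2}h(c)^{1/2}\bigl(e^{i\kappa\theta_0},e^{i\kappa\theta_1},e^{i\kappa\theta_2}\bigr).
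$$
We have $\pa_a\phi\cdot\pa_b\phi=\rho^{-1}h(c)(\delta_{ab}-\theta_a\theta_b)+\kappa^{-2}E_{ab}$, where $E_{ab}$ is a $C^1$-function independent of $\kappa$. Therefore, on $\rho=1$,
\begin{align*}
 \pa_t\phi\cdot\Box\phi&=\frac12\pa_t|\pa\phi|^2-\sum_{j=1}^2\pa_j(\pa_t\phi\cdot\pa_j\phi)\\
 &=(1-c^2)^2h'(c)+c(3c^2-2)h(c)+O(\kappa^{-2}).
\end{align*}
The main term vanishes for $c\ge3/4$, and it is negative for $c<3/4$. Indeed, this is clear for $c<-\sqrt{2/3}$. For the remaining $c$ we have $(1-c^2)^2\ge1/9$, $h'\le-11h$ and $c(3c^2-2)\le1$.

On the other hand, $(\pa_t\rho^{1/2})\Box\rho^{1/2}=c(1-6c^2)/8$ on $\rho=1$, which is negative for $c\ge1/2$. Taking first $\eps>0$ small and then $\kappa$ large, we see that $\rho^{1/2}P=(\eps\rho^{1/2},\phi)$ satisfies $V[P]\cdot W[P]>0$ on $\Sph^2$. This inequality persists if we approximate $P$ by polynomials in $C^2(\Sph^2)$ and append small non-zero multiples of $1$ and $\theta_0$ as new components. Call the result $P^0$. Since $V[1]=\theta_0/2$ and $V[\theta_0]=1-\theta_0^2/2$, we have $\theta_0V[1]+V[\theta_0]=1$, which gives $\Lambda$.
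\end{proof}

We now prove Theorem~\ref{Thm2D}. Put $V^0=V[P^0]$ and $W^0=W[P^0]$. Choose $\delta>0$ so small that $\widetilde W=W^0-\delta V^0$ satisfies $V^0\cdot\widetilde W>0$ on $\Sph^2$. By Schm\"udgen's theorem~\cite{Sch}, a polynomial which is strictly positive on $\Sph^2$ coincides there with a finite sum of squares of polynomials. So we may write $V^0\cdot\widetilde W=\sum_i\sigma_i^2$. Then the matrix
$$
 B_0=\delta I+\widetilde W\otimes\Lambda-\Lambda\otimes\widetilde W+\sum_i(\sigma_i\Lambda)\otimes(\sigma_i\Lambda)
$$
satisfies $B_0V^0=W^0$.

Fix $l\ge2$ such that the entries of $P^0$, $\widetilde W$, $\Lambda$ and $\sigma_i\Lambda$ belong to $\cP_{l-1}$. Let $\Xi(\theta)$ be a vector whose components form an $L^2(\Sph^2)$-orthonormal basis of $\cP_l$. Its length is constant by rotation invariance, and we rescale it so that $|\Xi(\theta)|=1$. Every element of $\cP_l$ is a linear form in $\Xi(\theta)$, and every element of $\cP_{2l}$ is a quadratic form in $\Xi(\theta)$. In $B_0$, we replace $\delta I$ by $\delta|\xi|^2I$, and we replace $\widetilde W$, $\Lambda$ and $\sigma_i\Lambda$ by the corresponding linear forms in a free variable $\xi$. This gives a matrix $A_0(\xi)$ of quadratic forms with
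$$
 A_0(\Xi(\theta))=B_0(\theta),\qquad Y\cdot A_0(\xi)Y\ge\delta|\xi|^2|Y|^2\quad\text{for all }\xi,Y.
$$

Let $P^1$ be a vector whose components form a basis of $\cP_{l-1}$. The matrix $(W[P^1]-\delta V[P^1])\otimes\Lambda$ has entries in $\cP_{2l}$, so it equals $A_1(\Xi(\theta))$ for some matrix $A_1(\xi)$ of quadratic forms. For small $\eps>0$, we set
$$
 P=\begin{pmatrix}P^0\\ \eps P^1\end{pmatrix},\qquad
 A(\xi)=\begin{pmatrix}A_0(\xi)&0\\ \eps A_1(\xi)&\delta|\xi|^2I\end{pmatrix},\qquad
 u_*=\rho^{1/2}P(\theta).
$$
Then we have
\begin{equation}\label{AV}
 A(\Xi)V[P]=W[P],\qquad Y\cdot A(\xi)Y\ge\frac\delta2|\xi|^2|Y|^2\quad\text{for all }\xi,Y.
\end{equation}

The components of $\rho^{1/2}\pa u_*$ span $\cP_l$. Indeed, their span contains the constants because $\sum_a\pa_a(\rho^{1/2}\theta_a)=\frac52\rho^{-1/2}$, and then it contains every monomial of degree at most $l$ by \eqref{mono} and induction. Hence there is a constant linear map $L$ with $L\pa u_*=\rho^{-1/2}\Xi(\theta)$. There is also a quadratic form $Q$ with $Q(\Xi)=|V[P]|^2$. We choose $c_0>0$ such that $c_0Q(\xi)\le\delta|\xi|^2/2$ for all $\xi$, and we define
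$$
 F(\pa u)=-A(L\pa u)\,\pa_tu-c_0\bigl(|\pa_tu|^2-Q(L\pa u)\bigr)\pa_tu.
$$
This is a homogeneous cubic polynomial. By \eqref{AV}, it satisfies \eqref{diss}, and $\Box u_*=F(\pa u_*)$ in $\R^{1+2}\setminus\{0\}$.

Finally, take $f,g\in C_0^\infty$ which coincide with $u_*(-1,\cdot)$ and $\pa_tu_*(-1,\cdot)$ on $|x|\le1$. By uniqueness in cones, the smooth solution equals $u_*(t-1,x)$ for $|x|\le1-t$ and $t<\min\{T^*,1\}$. Since $V[P]$ vanishes nowhere, $|\pa_tu_*(t-1,0)|$ is a positive multiple of $(1-t)^{-1/2}$. Therefore $T^*\le1$, and Theorem~\ref{Thm2D} is proved. \qed

\appendix
\section{Proof of Lemma~\ref{LemBB}}

Put $A=\pa_X{\mathcal F}(0,X_0)$ and $Y=X-X_0$. The equation becomes $(z\pa_z-A)Y={\mathcal R}(z,Y)$, where ${\mathcal R}$ is holomorphic and ${\mathcal R}=O(|z|+|Y|^2)$. Consider the Banach space of real power series $Y=\sum_{k\ge1}Y_kz^k$ with the norm $\|Y\|=\sum_k|Y_k|\delta^k$. On this space, $(z\pa_z-A)^{-1}$ has norm at most $\sup_{k\ge1}|(k-A)^{-1}|<\infty$. The norm is submultiplicative. Hence, on the ball $\|Y\|\le\sqrt\delta$, the map $Y\mapsto{\mathcal R}(z,Y)$ is bounded by $C\delta$ and has Lipschitz constant at most $C\sqrt\delta$. For small $\delta$, the map $Y\mapsto(z\pa_z-A)^{-1}{\mathcal R}(z,Y)$ is therefore a contraction of this ball. The constants are uniform on a compact set of parameters, so the fixed point depends continuously on the parameter. \qed

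\end{document}
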